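\documentclass[letterpaper, reqno]{amsart}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{rmk}{Remark}

\newcommand{\E}{\mathbb{E}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbT}{\mathbb{T}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\av}[1]{\langle #1 \rangle}
\newcommand{\abs}[1]{\lvert #1 \rvert}
\newcommand{\norm}[1]{\lVert #1 \rVert}

\title[Blowup for fractional KdV with white noise dispersion]{On blowup and anomalous dissipation for periodic fractional KdV equations with white noise dispersion}
\author{Claude}
\date{Autonomous unpublished manuscript}

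\begin{document}

\begin{abstract}
We consider the periodic fractional KdV equation with white noise dispersion
\begin{equation*}
du = \partial_x \abs{D}^{\alpha-1} u \circ dW_t - \partial_x (u^2)\;dt
\end{equation*}
for $3/4 < \alpha < 1$. This equation is $L^2$ subcritical for the Brownian scaling, which is the condition under which white noise dispersion was conjectured to prevent blowup for the nonlinear Schr\"odinger equation. We prove that, nevertheless, every nonconstant smooth solution blows up in finite time almost surely. When a viscosity $\nu$ is added, the expected energy of every mean zero solution is $O(1/t)$, uniformly in $\nu$. We also prove matching upper and lower bounds for the fourth order structure function throughout the inertial range $\nu^{1/(1+\alpha)} \ll \ell \ll 1$. It scales like $\ell^{2-2\alpha}$, as predicted by the Kolmogorov--Zakharov theory of wave turbulence. The data are deterministic and of arbitrary size, and no kinetic limit is taken.
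\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the fractional Korteweg--de Vries equation with white noise dispersion on $\bbT = \bbR/(2\pi\bbZ)$:
\begin{equation}\label{eqn:main}
\left\{\begin{array}{l}
du = \partial_x \abs{D}^{\alpha-1} u \circ dW_t - \partial_x(u^2)\;dt + \nu \partial_x^2 u\;dt\\
u(t=0) = u_0
\end{array}\right.
\end{equation}
Here $u$ is real, $W$ is a single standard Brownian motion, and $\nu \in [0,1]$. For $\nu = 0$, the orders $\alpha = 3$ and $\alpha = 2$ give the modulated KdV and Benjamin--Ono equations of~\cite{CGLLO}. The noise only rotates the phases of the Fourier coefficients, so any transfer of energy between frequencies is the work of the deterministic nonlinearity.

White noise dispersion comes from the modeling of optical fibers, and most of the theory deals with the Schr\"odinger equation $i\,du = \Delta u \circ dW_t + \abs{u}^{p-1}u\,dt$. On the line, de Bouard and Debussche~\cite{dBD} and Debussche and Tsutsumi~\cite{DT} obtained global $L^2$ solutions for $p \leq 5$. On the torus, the cubic case was solved by Chouk and Gubinelli~\cite{CG}, and Stewart~\cite{Stewart} treated all $p \leq 3$ and proved analytic illposedness for $p = 5$. As discussed in~\cite{Stewart}, a central question is whether the noise prevents singularities. On the basis of simulations, Belaouar, de Bouard and Debussche~\cite{BdBD} conjectured global existence for $p < 9$, which is exactly the range in which the conserved $L^2$ norm is subcritical for the Brownian scaling. For equations of KdV type, irregular modulations are known to have a strong regularizing effect~\cite{CGLLO,GLLO,Robert2}, although Robert~\cite{Robert1} has cautioned that regularization by modulation is not systematic. For deterministic dispersion of order $\alpha < 1$, gradient blowup has been proved for suitably chosen steep data; see Oh and Pasqualotto~\cite{OP} and the references there.

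Random dispersion also appears in wave turbulence. That theory predicts that weakly interacting waves carry energy to high frequencies along a power law, the Kolmogorov--Zakharov spectrum~\cite{ZLF}. Rigorous work has mostly followed two directions. One is the derivation of kinetic equations from random data in a weakly nonlinear limit, without noise~\cite{DH} or with a noise acting on the phases~\cite{Faou,ST}. The other is the study of cascades for the kinetic equations themselves~\cite{CDG,SofferTran}. At the level of the original PDE, inertial range laws are known for the Burgers equation, where they are due to shocks~\cite{BK}, and for passive scalars~\cite{BBPS,Rowan}. We do not know of an earlier proof of a Kolmogorov--Zakharov scaling law, uniform in the viscosity, for a nonlinear dispersive PDE.

\subsection{Main results}

The mean of $u$ is conserved and can be removed by a Galilean transformation, so all functions will have mean zero. The inviscid equation is invariant in law under
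\begin{equation}\label{eqn:scaling}
u(t,x) \mapsto \lambda^{2\alpha - 1} u(\lambda^{2\alpha} t, \lambda x).
\end{equation}
On the line this multiplies the $L^2$ norm by $\lambda^{2\alpha - 3/2}$. Thus the analogue of $p < 9$ is $\alpha > 3/4$. Our first result shows that in this family of equations the prediction from scaling fails, and fails for every solution.

\begin{theorem}\label{thm:blowup}
Let $3/4 < \alpha < 1$ and $\nu = 0$. Let $u_0 \in H^2$ satisfy $0 < \norm{u_0}_{L^2} \leq M$. Then the maximal time of existence $T^*$ is almost surely finite, and $\int_0^{T^*} \norm{\partial_x u}_{L^\infty}\,dt = \infty$. Moreover,
\begin{equation*}
\bbP(T^* > t) \leq C \exp\left(-c \norm{u_0}_{L^2}^2\, t\right)
\end{equation*}
with $C, c > 0$ depending only on $\alpha$ and $M$.
\end{theorem}

Viscosity allows us to continue past the singularity. We find that all of the energy is dissipated, at a rate which does not degenerate as $\nu \to 0$:

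\begin{theorem}\label{thm:dissipation}
Let $3/4 < \alpha < 1$ and $\norm{u_0}_{L^2} \leq M$. There is a constant $C$ depending only on $\alpha$ and $M$ such that for all $0 < \nu \leq 1$ and $T > 0$,
\begin{equation*}
\E \norm{u(T)}_{L^2}^2 = \norm{u_0}_{L^2}^2 - 2\nu\, \E \int_0^T \norm{\partial_x u}_{L^2}^2\;dt \leq \frac{C}{T}.
\end{equation*}
\end{theorem}

The last result identifies the scaling of the cascade.

\begin{theorem}\label{thm:KZ}
Let $3/4 < \alpha < 1$. There are $c_*, C_* > 0$, depending only on $\alpha$, with the following property. For every nonzero $u_0 \in L^2$ and every sufficiently large $T$, there are $\ell_0, B > 0$ such that
\begin{equation*}
c_* \norm{u_0}_{L^2}^2\, \ell^{2 - 2\alpha} \leq \E \int_0^T \norm{u(t, \cdot + \ell) - u(t,\cdot)}_{L^4}^4\;dt \leq C_* \norm{u_0}_{L^2}^2\, \ell^{2-2\alpha}
\end{equation*}
whenever $0 < \nu \leq 1$ and $B \nu^{1/(1+\alpha)} \leq \ell \leq \ell_0$. The upper bound holds for all $0 < \ell \leq \ell_0$.
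\end{theorem}

This is the Kolmogorov--Zakharov exponent. Indeed, an interaction of three waves at frequency $K$ decorrelates in time $K^{-2\alpha}$. If $e_K$ is the energy at frequencies of size $K$, kinetic theory gives a flux of order $K^{2-2\alpha} e_K^2$. A constant flux then corresponds to the spectrum $\abs{k}^{\alpha - 2}$ and to increments of size $\ell^{(1-\alpha)/2}$. Shocks would give $\ell$ in place of $\ell^{2-2\alpha}$.

\begin{rmk}
Almost sure blowup persists if $W_t$ is replaced by $at + \epsilon W_t$ with $a \in \bbR$ and any $\epsilon \neq 0$. Rescaling time and amplitude reduces to $\epsilon = 1$. Theorem~\ref{thm:blowup} and the Cameron--Martin formula then give a positive lower bound, depending on the data only through $\norm{u_0}_{L^2}$, for the probability of blowup in a fixed time. The Markov property does the rest.
\end{rmk}

\begin{rmk}
We do not settle the conjecture of~\cite{BdBD} for the Schr\"odinger equation itself, and we prove nothing for $\alpha \leq 3/4$ or $\alpha \geq 1$. For the second order structure function, Theorem~\ref{thm:KZ} gives only the upper bound $O(\ell^{1-\alpha})$.
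\end{rmk}

\subsection{Plan of the proof and obstacles}

The main step is to show that the mean energy flux through frequency $K$ is comparable to $K^{2-2\alpha}\norm{u_K}_{L^4}^4$, after averaging over neighboring scales. The flux is a cubic form with no sign. The perturbed test function method~\cite{PSV} replaces it by a quartic form, whose values on the resonant set give the kernel of a kinetic equation. We show that this kernel is positive for logarithmic averages of the flux. There are three obstacles to turning this observation into a proof.

First, since $\alpha < 1$, a low frequency interacts with arbitrarily high ones without any gain from dispersion, and the quartic form contains oscillatory terms much larger than the flux. Removing them creates new terms of the same kind. We therefore perform infinitely many normal form reductions, as Guo, Kwon and Oh did in a different setting~\cite{GKO}. Each reduction costs a derivative of the symbol, but the frequencies involved are so lacunary that the series converges. Subcriticality lets us estimate the surplus factors by the $L^2$ norm.

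Second, one Brownian motion does not make the phases independent, so we cannot discard the nearly resonant terms. Instead we prove an inequality of G\r{a}rding type: a quartic form whose symbol is nonnegative on the resonant set is almost nonnegative on average. Extracting a space-time bound from the sign of a symbol on the diagonal is in the spirit of Ifrim and Tataru~\cite{IT}. The resulting smoothing is a nonlinear counterpart of anomalous regularization in the Kraichnan model~\cite{GGM}, and the converse bound on the flux is modeled on~\cite{CCFS}.

Third, the low frequencies of a large solution are not weakly nonlinear. Here we use compactness. The states which lose no energy form a compact set. By means of rapidly oscillating paths, a device from control theory~\cite{AS}, we show that this set is invariant under a family of finite dimensional flows. Minimizing a negative Sobolev norm over it gives a contradiction.

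Section~\ref{sec:notation} sets up a calculus for multilinear forms. Section~\ref{sec:normal-form} contains the normal form reductions, and Section~\ref{sec:positivity} the lower bound for the flux. Theorems~\ref{thm:blowup} and~\ref{thm:dissipation} are proved in Section~\ref{sec:blowup}, and Theorem~\ref{thm:KZ} in Section~\ref{sec:KZ}.

\section{Notation and Preliminaries}\label{sec:notation}

We fix $3/4 < \alpha < 1$ and define the positive numbers
\begin{equation*}
s = \frac{1-\alpha}{2}, \qquad \beta = 2\alpha - \frac32, \qquad \gamma = \frac{s^2\beta}{4}.
\end{equation*}
Constants depend only on $\alpha$ unless we indicate otherwise. The torus carries its normalized measure, and $\norm{\cdot}_q$ is the $L^q$ norm. Let $\omega(\xi) = \operatorname{sgn}(\xi)\abs{\xi}^\alpha$, and let $U(a)$ be the Fourier multiplier $e^{ia\omega(k)}$. On $\Gamma_n = \{\xi \in \bbR^n : \xi_1 + \dots + \xi_n = 0\}$ we set $\Omega(\xi) = \sum_j \omega(\xi_j)$. On $\Gamma_3$ we have
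\begin{equation}\label{eqn:Delta}
\abs{\Omega} = \Delta(a,b) := a^\alpha + b^\alpha - (a+b)^\alpha \geq (2 - 2^\alpha)\min(a,b)^\alpha
\end{equation}
where $a,b$ are the two smallest of the $\abs{\xi_j}$. The inequality holds because $\Delta$ is strictly increasing in each variable on $(0,\infty)^2$.

By a solution of~\eqref{eqn:main} we mean $u = U(W_t)v$, where
\begin{equation}\label{eqn:interaction}
\partial_t v = -U(-W_t)\partial_x \bigl(U(W_t)v\bigr)^2 + \nu \partial_x^2 v.
\end{equation}
Since $U(a)$ is unitary and commutes with derivatives, the classical energy method for the Burgers equation applies to~\eqref{eqn:interaction} for every continuous path. If $\nu > 0$ and $u_0 \in L^2$, there is a unique global solution in $C_tL^2 \cap L^2_tH^1$, and it satisfies the energy equality. If $\nu = 0$ and $u_0 \in H^2$, there is a unique maximal solution in $C([0,T^*);H^2)$ with constant $L^2$ norm. When $T^* < \infty$, both $\norm{u(t)}_{H^2}$ and $\int_0^t \norm{\partial_x u}_\infty$ tend to infinity as $t \to T^*$. We adopt the convention that
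\begin{equation*}
u(t) = 0 \quad \text{for } t \geq T^*.
\end{equation*}
In both cases $u$ is then a Markov process with nonincreasing $L^2$ norm. We treat the two cases together, and always assume $\norm{u_0}_2 \leq M$ with $M \geq 1$.

Fix $T > 0$. Let $\tau = T$ if $\nu > 0$, and $\tau = T \wedge \inf\{t : \norm{u(t)}_{H^2} \geq R\}$ if $\nu = 0$. No constant will depend on $\nu$ or $R$. For a functional $F$ we write
\begin{equation*}
\av{F} = \E \int_0^\tau F(u(t))\;dt.
\end{equation*}
If $F$ is a polynomial in finitely many Fourier coefficients, It\^o's formula gives
\begin{equation}\label{eqn:ito}
\E F(u(\tau)) - F(u_0) = \av{\tfrac12 \cA^2 F + \cB F + \nu \cD F}
\end{equation}
where $\cA F(u) = \frac{d}{da} F(U(a)u)|_{a=0}$, $\cB F(u) = -F'(u)[\partial_x(u^2)]$ and $\cD F(u) = F'(u)[\partial_x^2 u]$.

The letters $H,J,K,L,N,\Lambda$ denote powers of two, at least $1$ unless stated otherwise. Choose an even function $p \geq 0$ supported in $\{1/2 \leq \abs{\xi} \leq 2\}$ with $\sum_{K \in 2^\bbZ} p(\xi/K) = 1$ for $\xi \neq 0$. Choose also $0 \leq \tilde p \leq 1$ supported in $\{1/3 \leq \abs{\xi} \leq 3\}$ and equal to $1$ on the support of $p$. We take both in a Gevrey class, so that their derivatives of order $d \geq 1$ are bounded by $(Cd)^{2d}$. Let $u_K = P_K u = p(D/K)u$. The quantities we want to control are
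\begin{equation*}
X_K = K^{4s}\norm{u_K}_4^4, \qquad Z_K = \sum_J \min\left(\tfrac JK, \tfrac KJ\right)^s X_J, \qquad Y = \sum_J J^{-\gamma} X_J,
\end{equation*}
and errors will be measured by $\cE = 1 + T + \av{Y}$. Since $X_K \lesssim M^2 K^{4s-1}\norm{\partial_x u}_2^2$, the sum $\sum_K \av{X_K}$ is finite. We will often use
\begin{equation}\label{eqn:basic}
\norm{u_J}_\infty \lesssim M J^{1/2}, \qquad \norm{u_J}_4 \leq J^{-s} \max\left(\tfrac JK, \tfrac KJ\right)^{s/4} Z_K^{1/4}, \qquad Z_K \leq K^\gamma Y.
\end{equation}

The form with symbol $m$ is $\sum_{k \in \Gamma_n \cap \bbZ^n} m(k) \prod_j \hat u(k_j)$. If $F$ is a form, $bF$ denotes the form whose symbol has been multiplied by $b$. Thus $\cA F = i\Omega F$. A \emph{block} of type $\bK = (K_1, \dots, K_n)$, where $K_1 \geq \dots \geq K_n$, is a form given as
\begin{equation*}
F(u) = \int_{\bbR^n} \int_\bbT \prod_{j=1}^n u_{K_j}(x + y_j)\;dx\,d\mu(y)
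\end{equation*}
for a complex measure $\mu$. Its size is measured by
\begin{equation*}
[F]_r = \int \Bigl(1 + \sum_j K_j \abs{y_j}\Bigr)^r d\abs{\mu}(y), \qquad r = 0,1,2,\dots
\end{equation*}
A block vanishes unless $K_1 \leq 4(K_2 + \dots + K_n)$. Apply~\eqref{eqn:ito} to a block $\Psi$, and estimate the boundary and viscous terms with the first two factors in $L^2$ and the others in $L^\infty$. Since $\nu\av{\norm{\partial_x u}_2^2} \leq M^2$, this gives
\begin{equation}\label{eqn:ito-block}
\abs{\av{\tfrac12 \cA^2 \Psi + \cB \Psi}} \leq (CM)^n [\Psi]_0 \prod_{j \geq 3} K_j^{1/2}.
\end{equation}

We need two operations on blocks, with some control on the constants.

\begin{lemma}\label{lem:multiplier}
Let $b$ be defined on $\Gamma_n \cap \{K_j/4 < \abs{\xi_j} < 4K_j \text{ for all } j\}$. Suppose that its derivatives of each order $d \geq 0$ in the variables $\xi_2/K_2, \dots, \xi_n/K_n$ are bounded by $A (C(d+1))^{2d}$. If $F$ is a block of type $\bK$, then so is $bF$, and $[bF]_r \leq e^{C(n+r)^2} A [F]_r$.
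\end{lemma}
\begin{proof}
We may multiply $b$ by $\prod_{j=1}^n \tilde p(\xi_j/K_j)$. In the rescaled variables the product is supported in $[-3,3]^{n-1}$. It obeys derivative bounds of the same form, because $K_j \leq K_1$. After $n + r$ integrations by parts, its inverse Fourier transform is at most $e^{C(n+r)^2} A (1 + \max_j \abs{y_j})^{-n-r}$. Undo the rescaling and convolve $\mu$ with this kernel. The claim follows since the weight in $[\cdot]_r$ is submultiplicative.
\end{proof}

\begin{lemma}\label{lem:B}
Let $\Psi$ be a block of type $\bK$. Then $\cB\Psi$ is a sum of blocks $G$ of degree $n+1$. There are $O(n)$ of them for each $L$, and they are of two kinds.
\begin{itemize}
\item[(T)] $L \leq K_1/16$, and the frequencies of $G$ are $L, K_1, \dots, K_n$, except that one $K_i \geq 16L$ may be changed by a factor of at most $4$. We have $[G]_r \leq e^{C(n+r)^2} L [\Psi]_{r+1}$.
\item[(M)] One frequency $K_i \leq 8L$ is replaced by two frequencies $L$ and $H$, with $L \leq H \leq 32L$. We have $[G]_0 \lesssim K_i [\Psi]_0$. If $K_i \geq K_1/8$, then also $[G]_r \leq e^{C(n+r)^2} K_i [\Psi]_r$.
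\end{itemize}
\end{lemma}
\begin{proof}
Write $u^2 = \sum_L u_L u^{(L)}$ with $u^{(L)} = u_L + 2\sum_{H > L} u_H$. Then $-\cB\Psi$ is the sum over $L$ and $i$ of the forms obtained by replacing the $i$th factor of $\Psi$ by
\begin{equation}\label{eqn:replaced}
\partial_x P_{K_i}(u_L u^{(L)})(x + y_i) = \int_\bbR \rho_{K_i}'(z)\, (u_L u^{(L)})(x + y_i - z)\;dz.
\end{equation}
Here $\rho_K$ is the kernel of $P_K$ on the line, and
\begin{equation}\label{eqn:kernel}
\int \abs{\rho_K'(z)} (1 + K\abs{z})^r\;dz \leq e^{C(r+1)^2} K.
\end{equation}
The kernel of $\tilde p(D/K)$ obeys the same bound. Hence $\partial_x u_K$ is a superposition of translates of $u_K$, with weights controlled by~\eqref{eqn:kernel}.

If $K_i \leq 8L$, only the pieces $u_H$ of $u^{(L)}$ with $H \leq 32L$ contribute, and we obtain blocks of kind (M). To get the weighted bound, translate $x$ so that the two new factors are evaluated at $x$. The other shifts become $y_j - y_i + z$, and $K_j \leq 8K_i$ for all $j$.

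Now let $i \in I = \{i : K_i \geq 16L\}$. In~\eqref{eqn:replaced} we can replace $u^{(L)}$ by $2\tilde u$, where $\tilde u = \sum_{K_i/4 \leq H \leq 4K_i} u_H$. Expanding $u_L$ around $x$, we see that~\eqref{eqn:replaced} is twice
\begin{equation*}
u_L(x)\, \partial_x u_{K_i}(x + y_i) + \int_0^1\!\! \int \rho_{K_i}'(z) (y_i - z)\, (\partial_x u_L)(x + t(y_i - z))\, \tilde u(x + y_i - z)\;dz\,dt.
\end{equation*}
The integral gives blocks of kind (T). The factor $y_i - z$ cancels the $K_i$ in~\eqref{eqn:kernel} at the price of one power of the weight. The first terms, summed over $i \in I$, combine to give $u_L \,\partial_x (\prod_{i \in I} u_{K_i}) \prod_{j \notin I} u_{K_j}$, with the shifts understood. After an integration by parts, the derivative falls on a factor of frequency less than $16L$. This again gives blocks of kind (T).
\end{proof}

\section{Normal form estimates}\label{sec:normal-form}

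In this section we reduce the energy flux to a quartic form in which all frequencies are comparable. Let $C_0$ be a large constant and $R_n = C_0 2^{n^3}$. A type of length $n \geq 3$ is \emph{admissible} if $K_1 \leq 8K_2$ and, when $n \geq 4$,
\begin{equation*}
K_j \geq C_0 K_{j+1} \quad (3 \leq j < n), \qquad K_3 \geq R_3 \cdots R_{n-1}, \qquad K_4 \geq K_3^s.
\end{equation*}
For a nonzero block, the condition $K_1 \leq 8K_2$ follows from the others. The blocks we meet will have size
\begin{equation*}
\sigma(\bK) = K_3 \prod_{j \geq 4} K_j^{1 - 2\alpha}.
\end{equation*}

\begin{lemma}\label{lem:division}
If $C_0$ is large enough and $F$ is a block of admissible type, then $[\Omega^{-2}F]_r \leq e^{C(n+r)^2} K_3^{-2\alpha} [F]_r$.
\end{lemma}
\begin{proof}
Let $\xi$ lie in the region of Lemma~\ref{lem:multiplier}, and put $\xi_3' = \xi_3 + \dots + \xi_n$. Then $\abs{\xi_3'} \geq K_3/8$, and $\Omega(\xi)$ differs from $\Omega(\xi_1, \xi_2, \xi_3')$ by $O(C_0^{-\alpha}K_3^\alpha)$. By~\eqref{eqn:Delta}, $\abs{\Omega(\xi)} \gtrsim K_3^\alpha$.

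As a function of $\xi_2, \dots, \xi_n$, the phase $\Omega$ extends holomorphically to the polydisc of radii $cK_j$ around $\xi$. There we have $\partial_j \Omega = \omega'(\xi_j) - \omega'(\xi_1)$. This is $O(K_j^{\alpha - 1})$ for $j \geq 3$. For $j = 2$ it is $O(K_3 K_1^{\alpha - 2})$, since $\omega'$ is even and $\xi_1 + \xi_2 = O(K_3)$. Thus $\Omega$ varies by $O(cK_3^\alpha)$ on the polydisc, uniformly in $n$. For small $c$ we get $\abs{\Omega^{-2}} \lesssim K_3^{-2\alpha}$ there. Now use Cauchy's estimates and Lemma~\ref{lem:multiplier}.
\end{proof}

The next lemma is one step of the reduction. For a block $G$ produced by Lemma~\ref{lem:B}, set
\begin{equation*}
\theta_G = \frac{K_3}{K_1} \min\left(\frac{L}{K_i}, \frac{K_i}{L}\right),
\end{equation*}
where $K_i$ is the replaced frequency in case (M), and $K_i$ is read as $K_3$ in case (T).

\begin{lemma}\label{lem:step}
Let $F$ be a block of admissible type $\bK$, with $[F]_r \leq A_r \sigma(\bK)$ for all $r$.

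\textup{(a)} If $K_3 < K_1^s$, then $\abs{\av{F}} \leq (CM)^n A_0 K_1^{-3\gamma} \cE$.

\textup{(b)} If $K_3 \geq K_1^s$ and $\Psi = 2\Omega^{-2}F$, then $\abs{\av{F - \cB\Psi}} \leq e^{Cn^2} M^n A_0 K_1^{-3\gamma}$. Each nonzero block $G$ of $\cB\Psi$ falls into one of two classes.
\begin{itemize}
\item \emph{Oscillatory blocks} have an admissible type $\bK'$ with $K_1' \geq K_1/8$, and $[G]_r \leq e^{C(n+r)^2} A_{r+1} \sigma(\bK')$. The type $\bK'$ determines $\bK$ and $L$ up to $O(1)$ choices.
\item \emph{Terminal blocks} satisfy
\begin{equation}\label{eqn:terminal}
\abs{G(u)} \leq e^{Cn^3} A_1\, \theta_G^{3s/2}\, Z_{K_1} \prod_{j=4}^n M K_j^{-\beta}.
\end{equation}
This estimate uses only the type of $G$ and the bound on $[G]_0$.
\end{itemize}
\end{lemma}
\begin{proof}
Note that $K^{1-2\alpha} K^{1/2} = K^{-\beta}$. Placing the first two factors in $L^2$ and the rest in $L^\infty$ gives
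\begin{equation}\label{eqn:crude}
\abs{F(u)} \leq (CM)^n A_0 K_3^{3/2} \norm{u_{K_1}}_2 \norm{u_{K_2}}_2.
\end{equation}
In case (a), this is at most $(CM)^n A_0 K_1^{-s/2} Z_{K_1}^{1/2}$, and the claim follows from~\eqref{eqn:basic}.

In case (b), $\frac12 \cA^2 \Psi = -F$, and Lemma~\ref{lem:division} gives
\begin{equation*}
[\Psi]_r \leq e^{C(n+r)^2} A_r \prod_{j \geq 3} K_j^{1-2\alpha}.
\end{equation*}
The first claim follows from~\eqref{eqn:ito-block}, because $K_3^{-\beta} \leq K_1^{-s\beta}$.

We call $G$ oscillatory if it is of kind (T) with $L \geq 8R_nK_3$, or of kind (M) with $K_i \geq 8R_nK_3$. In the first case, $K_3' = L$ and $K_1', K_2' \sim K_1$. In the second, $i \leq 2$ and the three largest frequencies are $L$, $H$ and $K_{3-i}$, so $K_i/8 \leq K_3' \leq K_1$. In both cases
\begin{equation*}
(K_4', \dots, K_{n+1}') = (K_3, \dots, K_n), \qquad K_3' \geq R_n K_3, \qquad K_4' \geq K_1^s \geq (K_3')^s.
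\end{equation*}
The assertions about oscillatory blocks now follow from Lemma~\ref{lem:B}.

For the remaining blocks, we put four factors in $L^4$ and the others in $L^\infty$, and use~\eqref{eqn:basic} with $K = K_1$. An $L^\infty$ factor at frequency $\sim K_j$ combines with $K_j^{1-2\alpha}$ to give $CMK_j^{-\beta}$. We list what is left, apart from $e^{Cn^2}A_1 Z_{K_1}$, recalling that $1 - 2\alpha = 4s - 1$.

For kind (T), the $L^4$ factors are at frequencies $L$ and $\sim K_1, K_2, K_3$. We get
\begin{equation*}
L K_3^{4s-1} \cdot K_1^{-2s} (K_3 L)^{-s} \left(\frac{K_1^2}{K_3L}\right)^{s/4} = \left(\frac{L}{K_3}\right)^{1 - 5s/4} \left(\frac{K_3}{K_1}\right)^{3s/2},
\end{equation*}
where $L < 8R_nK_3$. For kind (M) with $i \leq 2$, they are at $L, H, K_{3-i}, K_3$. We get
\begin{equation*}
K_1 K_3^{4s-1} \cdot L^{-2s} (K_1K_3)^{-s} \left(\frac{L^2}{K_1K_3}\right)^{s/4} = \left(\frac{K_1}{K_3}\right)^{1 - 11s/4} \left(\frac{K_1}{L}\right)^{3s/2},
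\end{equation*}
where $K_1 \leq 64 R_n K_3$. For kind (M) with $i \geq 3$, they are at $L, H, K_1, K_2$. We get
\begin{equation*}
K_i^{4s} \cdot (K_1 L)^{-2s} \left(\frac{K_1L}{K_i^2}\right)^{s/2} = \left(\frac{K_i}{K_1}\right)^{3s/2} \left(\frac{K_i}{L}\right)^{3s/2}.
\end{equation*}
If $i \geq 4$, the $L^\infty$ factors give $K_3^{-\beta}$ in place of $K_i^{-\beta}$, which is smaller. All three expressions are $O(R_n^2 \theta_G^{3s/2})$, and~\eqref{eqn:terminal} follows.
\end{proof}

\begin{prop}\label{prop:oscillatory}
Let $F = \sum_\bK F_\bK$ be a sum of blocks, indexed by admissible types of length $4$ with $K_1 \geq N/16$. If $[F_\bK]_r \leq e^{C(r+1)^2}\sigma(\bK)$ for all $r$, then $\abs{\av{F}} \lesssim_M N^{-\gamma}\cE$.
\end{prop}
\begin{proof}
Put $F^{(4)} = F$. Given $F^{(n)}$, apply Lemma~\ref{lem:step} to each of its blocks. Let $F^{(n+1)}$ be the sum of the resulting oscillatory blocks, grouped by type. The blocks of $F^{(n)}$ then satisfy $[F^{(n)}_\bK]_r \leq A_{n,r}\sigma(\bK)$, where $A_{n+1,r} \leq e^{C(n+r)^2} A_{n,r+1}$. Hence $A_{n,r} \leq e^{C(n+r)^3}$. Their types satisfy
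\begin{equation}\label{eqn:K1-large}
K_1 \geq \max\left(8^{-n}N,\ 2^{cn^4}\right).
\end{equation}
The number of types with a given $K_1$ is at most $(1 + \log_2 K_1)^n \leq (Cn)^n K_1^\gamma$.

By~\eqref{eqn:crude}, $\abs{F^{(n)}_\bK(u)} \leq e^{Cn^3} M^n K_1^{-1/2} \norm{\partial_x u}_2^2$. Since $\av{\norm{\partial_x u}_2^2}$ is finite, the sums converge absolutely, and $\av{F^{(n)}} \to 0$ by~\eqref{eqn:K1-large}.

In case (b) of Lemma~\ref{lem:step} we have $K_4 \geq K_3^s \geq K_1^{s^2}$, so $K_4^{-\beta} Z_{K_1} \leq K_1^{-3\gamma} Y$. The factors $\theta_G^{3s/2}$ are summable in $L$. In either case, then, a block of $F^{(n)}$ contributes at most $e^{Cn^3}M^n K_1^{-3\gamma}\cE$ to $\av{F^{(n)} - F^{(n+1)}}$. Summing over types and using~\eqref{eqn:K1-large}, we obtain
\begin{equation*}
\abs{\av{F^{(n)} - F^{(n+1)}}} \leq e^{Cn^3} M^n 2^{-c\gamma n^4} N^{-\gamma} \cE,
\end{equation*}
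which is summable in $n$.
\end{proof}

We can now treat the flux. Let $\phi_N(\xi) = \int_0^{\abs{\xi}} p(\eta/N)\,d\eta/\eta$. This function vanishes for $\abs{\xi} \leq N/2$ and equals $\log 2$ for $\abs{\xi} \geq 2N$. Define the energy below $N$ and the flux through $N$ by
\begin{equation*}
\Phi_N(u) = \sum_k (\log 2 - \phi_N(k))\abs{\hat u(k)}^2, \qquad \Pi_N = -\cB\Phi_N.
\end{equation*}
Since $\cA\Phi_N = 0$, equation~\eqref{eqn:ito} reads
\begin{equation}\label{eqn:balance}
\av{\Pi_N} = \Phi_N(u_0) - \E\Phi_N(u(\tau)) + \nu\av{\cD\Phi_N}, \qquad \cD\Phi_N \leq 0.
\end{equation}
The form $\Pi_N$ is cubic, with symbol $\frac{2i}{3} g_N$, where $g_N(\xi) = \sum_{j=1}^3 \xi_j \phi_N(\xi_j)$.

In any number of variables, let $\chi_\Lambda(\xi)$ be the sum of $\prod_j p(\xi_j/K_j)$ over all $K_j \in 2^\bbZ$ with $\max K_j \leq \Lambda \min K_j$. This function takes values in $[0,1]$. It equals $1$ when $\max\abs{\xi_j}/\min\abs{\xi_j} \leq \Lambda/4$, and $0$ when this ratio is at least $4\Lambda$. For $\Lambda \geq 16$, let $Q_N$ be the quartic form whose symbol $q_N$ is the symmetrization of
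\begin{equation}\label{eqn:q}
4\chi_\Lambda(\xi)\,(\xi_1 + \xi_2)\, \frac{\chi_{32\Lambda}\, g_N}{\Omega^2}(\xi_1 + \xi_2, \xi_3, \xi_4).
\end{equation}
This makes sense for all $N \in 2^\bbZ$. We have $q_N(\xi) = N^{4s} q_1(\xi/N)$, and $q_1$ is smooth with compact support in $\Gamma_4^* = \Gamma_4 \cap (\bbR \setminus \{0\})^4$.

\begin{prop}\label{prop:flux}
For $N \geq 1$,
\begin{align}
\abs{\av{\Pi_N}} &\leq C\av{Z_N} + C_M N^{-\gamma}\cE, \label{eqn:flux-upper}\\
\abs{\av{\Pi_N - Q_N}} &\leq C\Lambda^{-s/4}\av{Z_N} + C_{M,\Lambda} N^{-\gamma}\cE. \label{eqn:flux-local}
\end{align}
\end{prop}
\begin{proof}
Decompose each factor of $\Pi_N$ dyadically. This gives forms $F_\bK$ with $K_1 \geq N/2$ and $K_3 \leq 2N$, since $g_N$ vanishes otherwise. We claim that $g_N$ satisfies the hypothesis of Lemma~\ref{lem:multiplier} with $A \sim K_3$. Put $\psi(\xi) = \xi\phi_N(\xi)$. If $K_3 > K_2/32$, each term $\psi(\xi_j)$ does so separately. Otherwise, use
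\begin{equation*}
g_N = \psi(\xi_3) - \xi_3 \int_0^1 \psi'(\xi_2 + t\xi_3)\;dt.
\end{equation*}
Thus $F_\bK$ is a block with $[F_\bK]_r \leq e^{C(r+1)^2} K_3$.

Apply Lemma~\ref{lem:step} to each $F_\bK$, and Proposition~\ref{prop:oscillatory} to the oscillatory blocks. We find that
\begin{equation}\label{eqn:flux-terminal}
\av{\Pi_N} = \sum_{G \text{ terminal}} \av{G} + O_M(N^{-\gamma}\cE), \qquad \abs{G} \lesssim \theta_G^{3s/2} Z_{K_1}.
\end{equation}
Since $Z_{K_1} \lesssim (K_1/N)^s Z_N$, we have
\begin{equation}\label{eqn:theta-sum}
\sum_G \theta_G^{5s/4} Z_{K_1} \lesssim \sum_{K_1 \geq N/2}\ \sum_{K_3 \leq 2N} \left(\frac{K_3}{K_1}\right)^{5s/4} \left(\frac{K_1}{N}\right)^s Z_N \lesssim Z_N.
\end{equation}
This proves~\eqref{eqn:flux-upper}.

For~\eqref{eqn:flux-local}, we may assume that $N$ is large in terms of $\Lambda$, since otherwise $\Pi_N$ and $Q_N$ are $O_{M,\Lambda}(1)$. Call $F_\bK$ near if $K_1 \leq 32\Lambda K_3$. Near blocks then fall under case (b) of Lemma~\ref{lem:step}. The sum $\Psi$ of their correctors has symbol $\frac{4i}{3}\chi_{32\Lambda}\, g_N \Omega^{-2}$, and so $Q_N = \chi_\Lambda \cB\Psi$.

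On the support of a quartic block, $\chi_\Lambda$ is a sum of at most $3^4$ products of Littlewood--Paley multipliers. It therefore increases $[\cdot]_r$ by a factor of at most $e^{C(r+1)^2}$, uniformly in $\Lambda$. By Proposition~\ref{prop:oscillatory}, up to $O_M(N^{-\gamma}\cE)$, the average $\av{Q_N}$ is the sum of $\av{\chi_\Lambda G}$ over the terminal blocks coming from near blocks.

Compare this with~\eqref{eqn:flux-terminal}. If $G$ does not come from a near block, then $\theta_G \leq \Lambda^{-1}$. If it does, and $(1 - \chi_\Lambda)G \neq 0$, then the ratio of its smallest frequency to its largest is $O(\Lambda^{-1})$. In each of the three terminal cases this ratio is $\gtrsim \theta_G$. So only blocks with $\theta_G \lesssim \Lambda^{-1}$ contribute to the difference, and~\eqref{eqn:flux-local} follows from~\eqref{eqn:theta-sum}.
\end{proof}

\section{Positivity of the flux}\label{sec:positivity}

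We first show that the sign of a quartic form is governed by the resonant values of its symbol. A form is \emph{local at scale $K$} if its symbol is $K^{4s} b(k/K)$, with $b$ in a fixed bounded subset of $C_c^\infty(\Gamma_4^*)$. In the next lemma, constants may depend on this subset.

\begin{lemma}\label{lem:garding}
Let $G$ be local at scale $K$. Suppose that $b$ is real, even and symmetric, and that $b(\xi, \zeta, -\xi, -\zeta) \geq 0$ for all $\xi, \zeta > 0$. Then, for every $\eta > 0$,
\begin{equation*}
\av{G} \geq -\eta\av{Z_K} - C_{M,\eta} K^{-\gamma}\cE.
\end{equation*}
\end{lemma}
\begin{proof}
Let $\cA_K = K^{-\alpha}\cA$, and let $\Xi$ be any local form. It is a sum of $O(1)$ blocks with all frequencies $\sim K$ and $[\cdot]_1 \lesssim K^{4s}$. Expand $\cB\Xi$ by Lemma~\ref{lem:B}. Put one factor of frequency $\sim K$ in $L^\infty$, and the four others, including those at $L$ and $H$, in $L^4$. This gives
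\begin{equation*}
K^{-2\alpha}\abs{\cB\Xi} \lesssim M K^{-\beta} Z_K \biggl( \sum_{L \lesssim K} \Bigl(\frac LK\Bigr)^{1 - 5s/4} + \sum_{L \gtrsim K} \Bigl(\frac KL\Bigr)^{3s/2} \biggr) \lesssim M K^{-\gamma} Y.
\end{equation*}
For $K^{-2\alpha}\Xi$, the right side of~\eqref{eqn:ito-block} is $O_M(K^{-2\beta})$. Hence
\begin{equation}\label{eqn:A2}
\abs{\av{\cA_K^2 \Xi}} \lesssim_M K^{-\gamma}\cE.
\end{equation}

Next we estimate $\av{\cA_K\Xi}$. Fix $a_0 \geq 1$. For $\abs{a} \leq a_0$, the forms $\Xi_a = \Xi \circ U(aK^{-\alpha})$ are local, with bounds depending on $a_0$. By~\eqref{eqn:A2} and Taylor's formula,
\begin{equation*}
\av{\Xi_{\pm a_0}} = \av{\Xi} \pm a_0\av{\cA_K\Xi} + O_{M,a_0}(K^{-\gamma}\cE).
\end{equation*}
We have $\abs{\Xi} \lesssim V$ for the local form $V = \sum_{J \sim K} X_J$, and the same expansion holds for $V$. Up to errors $O_{M,a_0}(K^{-\gamma}\cE)$, it follows that
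\begin{equation*}
2a_0\abs{\av{\cA_K\Xi}} = \abs{\av{\Xi_{a_0} - \Xi_{-a_0}}} \lesssim \av{V_{a_0} + V_{-a_0}} = 2\av{V}.
\end{equation*}
Therefore
\begin{equation}\label{eqn:A1}
\abs{\av{\cA_K\Xi}} \leq C a_0^{-1}\av{Z_K} + C_{M,a_0} K^{-\gamma}\cE.
\end{equation}

It remains to write $G$ as the sum of a nonnegative form, a small form, and a form $\cA_K\Xi$. We split $\Gamma_4^*$ according to the signs of the frequencies. Where three signs agree, $\Omega \neq 0$ by strict subadditivity, and $b$ is $i\Omega$ times a smooth symbol. The other six regions contribute equally. Consider the one consisting of points $(\xi_1, \xi_2, -\xi_3, -\xi_4)$ with all $\xi_j > 0$. Set $x = \xi_3 - \xi_1$ and $y = \xi_4 - \xi_1$. Then
\begin{equation}\label{eqn:factor}
\Omega = xy \int_0^1\!\!\int_0^1 \omega''(\xi_1 + tx + t'y)\;dt\,dt',
\end{equation}
and the integral is smooth and strictly negative.

Let $\kappa(\xi_1,\xi_2) = b(\xi_1,\xi_2,-\xi_1,-\xi_2)$. Take a real symmetric $\vartheta \in C_c^\infty((0,\infty)^2)$ equal to $1$ on the support of $\kappa$, and put $f = \vartheta\sqrt{\kappa + \epsilon}$. The function
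\begin{equation*}
b - f(\xi_1,\xi_2) f(\xi_3,\xi_4) + \epsilon\, \vartheta(\xi_1,\xi_2)\vartheta(\xi_3,\xi_4)
\end{equation*}
vanishes when $x = 0$ and when $y = 0$. By Taylor's formula and~\eqref{eqn:factor}, it is $i\Omega$ times a smooth compactly supported symbol, with bounds depending on $\epsilon$. The form associated with $f(\xi_1,\xi_2)f(\xi_3,\xi_4)$ is
\begin{equation*}
K^{4s}\sum_k \biggl\lvert \sum_{k_1 + k_2 = k} f\Bigl(\frac{k_1}{K}, \frac{k_2}{K}\Bigr) \hat u(k_1)\hat u(k_2) \biggr\rvert^2 \geq 0.
\end{equation*}
The form associated with $\epsilon\,\vartheta\vartheta$ is $O(\epsilon Z_K)$. We conclude by choosing first $\epsilon$ small, and then $a_0$ large in~\eqref{eqn:A1}.
\end{proof}

The resonant values will be positive because of the following fact. Let $h(a,b) = (a+b)\log(a+b) - a\log a - b\log b$, which is positive for $a, b > 0$.

\begin{lemma}\label{lem:monotone}
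For fixed $b > 0$, the function $a \mapsto a\,h(a,b)/\Delta(a,b)^2$ is increasing on $(0,\infty)$.
\end{lemma}
\begin{proof}
Both $h$ and $\Delta$ vanish at $a = 0$, and
\begin{equation*}
\partial_a h = \int_a^{a+b} t^{-1}\;dt, \qquad \partial_a \Delta = \alpha(1-\alpha)\int_a^{a+b} t^{\alpha - 2}\;dt.
\end{equation*}
Thus $\Delta$ is concave in $a$, and $a/\Delta$ increases. Up to a constant, $\partial_a h/\partial_a\Delta$ is the mean of $t^{1-\alpha}$ over $[a, a+b]$ with respect to $t^{\alpha-2}dt$, so it increases with $a$. The quotient $h/\Delta$ is a weighted mean of this ratio over $(0,a)$, so it increases as well.
\end{proof}

We come to the main estimate of the paper.

\begin{theorem}\label{thm:main-estimate}
There are $c > 0$ and $0 < \delta \leq \gamma/2$, depending only on $\alpha$, such that the following holds. Given $K_0 \geq 1$, let $w_K = \min(K/K_0, K_0/K)^\delta$ and $\Phi^w = \sum_{N \geq 1} w_N\Phi_N$. Then, for all $\nu \in [0,1]$ and $T > 0$,
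\begin{equation}\label{eqn:main-estimate}
\E\Phi^w(u(T)) + c\sum_K w_K\, \E\int_0^T X_K\;dt \leq \Phi^w(u_0) + C_M(1+T)K_0^{-\delta}.
\end{equation}
Moreover, $\E\int_0^T Y\,dt \leq C_M(1+T)$.
\end{theorem}
\begin{proof}
Let $q^w = \sum_{N \in 2^\bbZ} w_N q_N$ and $h^w(a,b) = \sum_{N \in 2^\bbZ} w_N g_N(a+b,-a,-b)$. Symmetrizing~\eqref{eqn:q} over the six choices of a pair of frequencies, we find for $\xi \geq \zeta > 0$ that
\begin{equation}\label{eqn:resonant}
q^w(\xi,\zeta,-\xi,-\zeta) = \frac43 \chi_\Lambda \left[ \frac{(\xi + \zeta)\,h^w(\xi,\zeta)}{\Delta(\xi,\zeta)^2} - \chi' \,\frac{(\xi - \zeta)\,h^w(\xi - \zeta,\zeta)}{\Delta(\xi - \zeta,\zeta)^2} \right].
\end{equation}
Here $\chi' = \chi_{32\Lambda}(\xi - \zeta, \zeta, -\xi) \in [0,1]$. The pairs with sum zero do not contribute, and the cutoff in the first term equals $1$ because $\xi \leq 4\Lambda\zeta$ on the support of $\chi_\Lambda$.

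If all the weights were equal to $1$, we would have $h^w = h$. By Lemma~\ref{lem:monotone}, the bracket would then be at least $\zeta h(\xi,\zeta)/\Delta(\xi,\zeta)^2$, a positive function homogeneous of degree $4s$. Now let $K \leq \xi < 2K$ and $\xi \leq 4\Lambda\zeta$. Only scales $N \sim_\Lambda K$ enter the bracket, and for these $w_N/w_K = 1 + O_\Lambda(\delta)$. Hence, if $\delta$ is small in terms of $\Lambda$, the bracket is at least $\frac12 w_K \zeta h(\xi,\zeta)/\Delta(\xi,\zeta)^2$. Also, $\chi_\Lambda = 1$ when $\xi \leq 4\zeta$. So there is $c_1 > 0$, \emph{independent of $\Lambda$}, such that the symbol
\begin{equation*}
m(\xi) = q^w(\xi) - c_1\sum_{K \in 2^\bbZ} w_K K^{4s}\prod_{j=1}^4 p(\xi_j/K)
\end{equation*}
is nonnegative at all points $(\xi,\zeta,-\xi,-\zeta)$ with $\xi, \zeta > 0$.

The symbols $w_K^{-1}m(\xi)\,p(\abs{\xi}/K)$ define local forms at scale $K$, uniformly in $K$ and $K_0$. Apply Lemma~\ref{lem:garding} to each of them, multiply by $w_K$, and sum. Then use~\eqref{eqn:flux-local}. For $\delta \leq \gamma/2$ we have
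\begin{equation*}
\sum_K w_K Z_K \lesssim \sum_K w_K X_K, \qquad \sum_K w_K K^{-\gamma} \lesssim K_0^{-\delta},
\end{equation*}
and the terms $w_NQ_N$ with $N < 1$ add up to $O_{M,\Lambda}(K_0^{-\delta})$. We arrive at
\begin{equation*}
\sum_{N \geq 1} w_N\av{\Pi_N} \geq \bigl(c_1 - C\Lambda^{-s/4} - C\eta\bigr)\sum_K w_K\av{X_K} - C_{M,\Lambda,\eta}K_0^{-\delta}\cE.
\end{equation*}
Fix $\Lambda$ large and $\eta$ small, and then fix $\delta$. By~\eqref{eqn:balance},
\begin{equation}\label{eqn:almost}
\E\Phi^w(u(\tau)) + \frac{c_1}{2}\sum_K w_K\av{X_K} \leq \Phi^w(u_0) + C_M K_0^{-\delta}(1 + T + \av{Y}).
\end{equation}

Take $K_0 = 1$ first. Since $\delta < \gamma$, we have $Y \leq \epsilon\sum_K K^{-\delta}X_K + C_{M,\epsilon}$ for every $\epsilon > 0$. We can thus absorb $\av{Y}$ into the left side, and obtain $\av{Y} \leq C_M(1+T)$. Inserting this in~\eqref{eqn:almost} proves the theorem for $\nu > 0$. For $\nu = 0$, let $R \to \infty$ and use Fatou's lemma, recalling that $u(T) = 0$ if $T \geq T^*$.
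\end{proof}

\section{Blowup and anomalous dissipation}\label{sec:blowup}

Define the expected loss of energy by
\begin{equation*}
D(u_0,\nu,T) = \norm{u_0}_2^2 - \E\norm{u(T)}_2^2.
\end{equation*}
For $\nu = 0$ this is $\norm{u_0}_2^2\,\bbP(T^* \leq T)$. Theorem~\ref{thm:main-estimate} shows that energy at high frequencies cannot be conserved:

\begin{lemma}\label{lem:tail}
For every $K_0 \geq 1$,
\begin{equation*}
\sum_{\abs{k} \geq 2K_0}\abs{\hat u_0(k)}^2 \leq C\, D(u_0,\nu,1) + C_M K_0^{-\delta}.
\end{equation*}
\end{lemma}
\begin{proof}
Let $S = \log 2\sum_{N \geq 1}w_N$, so $S \lesssim 1$. The quadratic form $\Phi^+(u) = S\norm{u}_2^2 - \Phi^w(u)$ has the multiplier $\sum_N w_N\phi_N(k)$. This is nonnegative, at least $\log 2$ for $\abs{k} \geq 2K_0$, and at most $C(\abs{k}/K_0)^\delta$. In particular,
\begin{equation*}
\Phi^+(u) \lesssim K_0^{-\delta}\sum_K K^{\delta - 2s}X_K^{1/2} \lesssim K_0^{-\delta}(1 + Y).
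\end{equation*}
For $t \leq 1$, \eqref{eqn:main-estimate} gives $\Phi^+(u_0) \leq S\,D(u_0,\nu,1) + \E\Phi^+(u(t)) + C_MK_0^{-\delta}$. Integrate over $t \in [0,1]$ and use the bound on $Y$.
\end{proof}

We now show that all solutions lose energy.

\begin{prop}\label{prop:loss}
For $0 < m \leq M$ there are $T_0, c_0 > 0$ such that $D(u_0,\nu,T_0) \geq c_0$ whenever $m \leq \norm{u_0}_2 \leq M$ and $\nu \in [0,1]$.
\end{prop}
\begin{proof}
Suppose not. Then, for some $m_* > 0$, there is a sequence $(f_n,\nu_n)$ such that
\begin{equation*}
\norm{f_n}_2 \to m_*, \qquad D(f_n,\nu_n,T) \to 0 \quad\text{for every } T.
\end{equation*}
Call any sequence with these two properties \emph{conservative}. Poincar\'e's inequality forces $\nu_n \to 0$, and by Lemma~\ref{lem:tail} the sequence $f_n$ is precompact in $L^2$. Let $\cK$ be the set of $L^2$ limits of conservative sequences. It is nonempty, it lies on the sphere of radius $m_*$, and it is closed by a diagonal argument. Its elements satisfy a uniform tail bound by Lemma~\ref{lem:tail}, so $\cK$ is compact.

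\emph{Step 1: following a prescribed path.} Let $f \in \cK$, and let $z \in C([0,t_1])$ with $z(0) = 0$. We claim that there is $v \in C([0,t_1];L^2)$ with $v(0) = f$ and $U(z(t))v(t) \in \cK$ for all $t$, whose Fourier coefficients solve
\begin{equation}\label{eqn:controlled}
\dot v_k = -ik\sum_{k_1 + k_2 = k} e^{iz(t)(\omega(k_1) + \omega(k_2) - \omega(k))} v_{k_1}v_{k_2}.
\end{equation}

Take a conservative sequence with $f_n \to f$, and let $u_n$ be the corresponding solutions. For fixed $t$ and $j$, consider the nonnegative random variables $\norm{f_n}_2^2 - \norm{u_n(t_1)}_2^2$ and $D(u_n(t),\nu_n,j)$. Their expectations tend to zero as $n \to \infty$; for the second one, this follows from the Markov property. The event $\sup_{[0,t_1]}\abs{W - z} \leq 1/j$ has a positive probability, independent of $n$. We can therefore choose $n = n_j \geq j$ and a sample path $W^j$ in this event for which the variables above are at most $1/j$, for the first $j$ rationals $t \in [0,t_1]$. Let $u^j$ be the resulting deterministic solution. For large $j$ it does not blow up on $[0,t_1]$. For each rational $t$, the sequence $(u^j(t),\nu_{n_j})$ is conservative.

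By~\eqref{eqn:interaction}, each Fourier coefficient of $U(-W^j)u^j$ is Lipschitz in time, uniformly in $j$. A subsequence thus converges weakly, at every time, to a weakly continuous function $v$. For rational $t$, precompactness gives $U(z(t))v(t) \in \cK$. Since $\cK$ is weakly closed, this holds for all $t$. Then $\norm{v(t)}_2 = m_* = \lim_j\norm{u^j(t)}_2$. So the convergence is strong, $v$ is continuous, and we can pass to the limit in~\eqref{eqn:interaction}.

\emph{Step 2: invariance of $\cK$.} Take $z$ linear with $z(t_1) = a$, and let $t_1 \to 0$. Then $v(t_1)$ converges weakly to $f$, so $U(a)f \in \cK$. In particular, the solutions of Step 1 take values in $\cK$.

Fix $\lambda > 0$ and a sign. Let $z_1$ be the inverse function of $a \mapsto a \pm \lambda^{-1}\sin(\lambda a)$, and let $z_j(t) = z_1(jt)$. For $\mu \neq 0$, as $j \to \infty$,
\begin{equation*}
\int_0^t e^{i\mu z_j(t')}\;dt' = \frac1j\int_0^{z_1(jt)} e^{i\mu a}(1 \pm \cos\lambda a)\;da \to \begin{cases} \pm t/2 & \abs{\mu} = \lambda\\ 0 & \abs{\mu} \neq \lambda.\end{cases}
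\end{equation*}
The corresponding solutions of~\eqref{eqn:controlled} on $[0,1]$ have uniformly Lipschitz coefficients and values in the compact set $\cK$. Hence a subsequence converges in $C([0,1];L^2)$. None of the phases in~\eqref{eqn:controlled} vanishes, by~\eqref{eqn:Delta}. After the change of time $t \mapsto \pm t/2$, the limit solves
\begin{equation}\label{eqn:triads}
\dot v_k = -ik\sum_{\substack{k_1 + k_2 = k\\ \abs{\omega(k_1) + \omega(k_2) - \omega(k)} = \lambda}} v_{k_1}v_{k_2}.
\end{equation}
This system involves only the triads $(a,b,a+b)$ of positive integers with $a \geq b$ and $\Delta(a,b) = \lambda$. There are finitely many of them, since~\eqref{eqn:Delta} bounds $b$ and $\Delta$ is strictly increasing in $a$. So~\eqref{eqn:triads} is a finite dimensional polynomial ODE, and its solutions starting in $\cK$ remain in $\cK$ for $\abs{t} \leq 1/2$.

\emph{Step 3: an extremal element.} Let $f$ minimize $\Theta(v) = \sum_{k \geq 1}k^{\alpha-1}\abs{v_k}^2$ over $\cK$, and put $n_k = \abs{\hat f(k)}^2$. Along the solution of~\eqref{eqn:triads} starting at $f$, we must have $\ddot\Theta(0) \geq 0$. A direct computation gives
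\begin{equation}\label{eqn:Theta}
\dot\Theta = -2\lambda\sum_{\substack{a,b \geq 1\\ \Delta(a,b) = \lambda}} \operatorname{Im}\left(v_av_b\overline{v_{a+b}}\right),
\end{equation}
where the sum is over ordered pairs.

Fix $b$ with $n_b > 0$. As $a \to \infty$, $\Delta(a,b)$ increases strictly to $b^\alpha$. A triad $(a',b',a'+b')$ with $a' \geq b'$ and $\Delta(a',b') \leq b^\alpha$ has bounded $b'$. For each $b' \neq b$, the values $\Delta(a',b')$ accumulate only at $(b')^\alpha \neq b^\alpha$. Consequently, for large $a$, the system with $\lambda = \Delta(a,b)$ consists of a single triad. Differentiating~\eqref{eqn:Theta}, we get
\begin{equation*}
0 \leq \ddot\Theta(0) = -8\lambda\bigl((a+b)n_an_b - (an_b + bn_a)n_{a+b}\bigr).
\end{equation*}
For large $a$ we also have $n_a \leq n_b$, and so $n_a \leq n_{a+b}$. Iterating, and using $n_k \to 0$, we see that $n_a = 0$ for all large $a$.

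Thus $f$ is a nonzero trigonometric polynomial. Now let $b$ be its highest frequency, and take $\lambda = \Delta(b,b)$. Any other triad $(a',b',a'+b')$ of the system has $a' > b$, by the monotonicity of $\Delta$. Two of its modes therefore vanish at $t = 0$, and it contributes neither to $\dot v(0)$ nor to $\ddot\Theta(0)$. Since $v_{2b}(0) = 0$ and $\dot v_{2b}(0) = -2ib\,v_b(0)^2$, we obtain $\ddot\Theta(0) = -4\lambda b\,n_b^2 < 0$. This is a contradiction.
\end{proof}

The rate of decay comes from the scaling symmetry.

\begin{prop}\label{prop:rate}
For all $\nu \in [0,1]$, $m > 0$ and $t > 0$,
\begin{equation*}
\bbP(\norm{u(t)}_2 > m) \leq C_M \exp(-c_M m^2 t).
\end{equation*}
\end{prop}
\begin{proof}
Let $\lambda = 2^j$ and $\epsilon_j = \lambda^{1-2\alpha}$, and suppose first that $\norm{u_0}_2 \leq \epsilon_j$. The rescaling~\eqref{eqn:scaling} produces a solution $\tilde u$ on $\bbT$, with viscosity $\nu\lambda^{2\alpha-2} \leq 1$, norm at most $1$, and frequencies in $\lambda\bbZ$. For $K_0 = \lambda$, we have
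\begin{equation*}
\norm{\tilde u}_2 \leq \sum_{K \geq \lambda}K^{-s}X_K(\tilde u)^{1/4} \lesssim \lambda^{-s}\Bigl(\sum_K w_KX_K(\tilde u)\Bigr)^{1/4}.
\end{equation*}
So~\eqref{eqn:main-estimate} gives $\E\int_0^1\norm{\tilde u}_2^4\,dt \lesssim \lambda^{-4s}$. In the original variables, this reads
\begin{equation*}
\E\int_0^{\lambda^{2\alpha}}\norm{u}_2^4\;dt \leq C_1\epsilon_j^2.
\end{equation*}
Since $\alpha < 1$, the time $t = 32C_1\epsilon_j^{-2} = 32C_1\lambda^{4\alpha-2}$ is less than $\lambda^{2\alpha}$ for $j \geq j_0(\alpha)$. The norm is nonincreasing and $\epsilon_{j+1} \geq \epsilon_j/2$, so at this time $\bbP(\norm{u(t)}_2 > \epsilon_{j+1}) \leq 1/2$. By the Markov property,
\begin{equation}\label{eqn:one-level}
\bbP(\norm{u(t)}_2 > \epsilon_{j+1}) \leq 2\exp(-c\epsilon_j^2t) \qquad\text{for all } t, \text{ if } \norm{u_0}_2 \leq \epsilon_j \text{ and } j \geq j_0.
\end{equation}

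For general data, apply Proposition~\ref{prop:loss} with $m = \epsilon_{j_0}$ on $n$ successive intervals. This gives $nc_0\,\bbP(\norm{u(nT_0)}_2 > \epsilon_{j_0}) \leq M^2$. Choosing $n$ large and iterating, we get
\begin{equation}\label{eqn:first-level}
\bbP(\norm{u(t)}_2 > \epsilon_{j_0}) \leq 2\exp(-c_Mt).
\end{equation}
This proves the proposition for $m \geq \epsilon_{j_0}$, as there is nothing to prove for $m \geq M$.

Otherwise, choose $j$ with $\epsilon_j \leq m < \epsilon_{j-1}$. We may assume $m^2t \geq 1$. Use~\eqref{eqn:first-level} on an interval of length $t/2$. Then, for $j_0 \leq i < j$, use~\eqref{eqn:one-level} at level $i$ on an interval of length $c't\epsilon_j/\epsilon_i$. For small $c'$ the total length is at most $t$, and
\begin{equation*}
\bbP(\norm{u(t)}_2 > m) \leq 2e^{-c_Mt/2} + 2\sum_{j_0 \leq i < j}e^{-cc'\epsilon_i\epsilon_jt} \leq C_Me^{-c_M'm^2t}. \qedhere
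\end{equation*}
\end{proof}

For $\nu = 0$, the event $\{T^* > t\}$ is the same as $\{\norm{u(t)}_2 > \norm{u_0}_2/2\}$, so Theorem~\ref{thm:blowup} follows. For $\nu > 0$, integrating the bound of Proposition~\ref{prop:rate} against $2m\,dm$ gives Theorem~\ref{thm:dissipation}.

\section{\texorpdfstring{$L^4$}{L4} scaling in the inertial range}\label{sec:KZ}

It remains to prove Theorem~\ref{thm:KZ}. Here $\nu > 0$, so $\tau = T$. Write $\delta_\ell u = u(\cdot + \ell) - u$. Keeping only the term $K = K_0$ in~\eqref{eqn:main-estimate}, we have
\begin{equation}\label{eqn:X-upper}
\av{X_K} \leq C\norm{u_0}_2^2 + C_M(1+T)K^{-\delta}.
\end{equation}
For $\ell \leq 1$, Minkowski's inequality gives
\begin{equation*}
\av{\norm{\delta_\ell u}_4^4}^{1/4} \lesssim \sum_K\min(1,K\ell)K^{-s}\av{X_K}^{1/4} \lesssim \ell^s\bigl(\norm{u_0}_2^2 + C_M(1+T)\ell^\delta\bigr)^{1/4}.
\end{equation*}
This is the upper bound, once $\ell_0$ is small.

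For the lower bound, Theorem~\ref{thm:dissipation} lets us take $T$ so large that $\E\norm{u(T)}_2^2 \leq \frac14\norm{u_0}_2^2$ for all $\nu$. By~\eqref{eqn:X-upper}, the viscous term in~\eqref{eqn:balance} satisfies
\begin{equation*}
\nu\abs{\av{\cD\Phi_N}} \lesssim \nu\sum_{K \leq 2N}K^{2-2s}\,T^{1/2}\av{X_K}^{1/2} \lesssim_{M,T} \nu N^{1+\alpha}.
\end{equation*}
Moreover, $\Phi_N(u_0) \to \log 2\,\norm{u_0}_2^2$ as $N \to \infty$. Suppose that $N$ is large and $\nu N^{1+\alpha}$ is small, in terms of $u_0$ and $T$. Then~\eqref{eqn:balance} gives $\av{\Pi_N} \geq \frac12\log 2\,\norm{u_0}_2^2$. Since $\cE \leq C_M(1+T)$, it follows from~\eqref{eqn:flux-upper} that
\begin{equation*}
\av{Z_N} \geq c\norm{u_0}_2^2.
\end{equation*}
By~\eqref{eqn:X-upper}, the frequencies outside $[N/A, AN]$ contribute at most
\begin{equation*}
CA^{-s}\norm{u_0}_2^2 + C_M(1+T)N^{-\delta}
\end{equation*}
to $\av{Z_N}$. Fix $A$ large, depending only on $\alpha$. For large $N$, there is then a frequency $K \in [N/A, AN]$ with $\av{X_K} \gtrsim \norm{u_0}_2^2$.

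Given $\ell$, choose $N$ with $1/2 < AN\ell \leq 1$. The conditions on $N$ hold when $B\nu^{1/(1+\alpha)} \leq \ell \leq \ell_0$, for suitable $B$ and $\ell_0$. We have $(2A^2)^{-1} \leq K\ell \leq 1$, so $p(\xi/K)/(e^{i\ell\xi} - 1)$ is an $L^4$ multiplier of norm $O(1)$. Therefore
\begin{equation*}
\av{\norm{\delta_\ell u}_4^4} \gtrsim K^{-4s}\av{X_K} \gtrsim \ell^{2-2\alpha}\norm{u_0}_2^2,
\end{equation*}
which completes the proof of Theorem~\ref{thm:KZ}.

\end{document}
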